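\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\E{\mathbb E}\def\HH{\mathbb H}\def\N{\mathbb N}
\def\d{\mathrm d}\def\e{\mathrm e}\def\<{\langle}\def\>{\rangle}
\def\si{\sigma}\def\ga{\gamma}\def\vv{\varepsilon}\def\ff{\frac}
\def\B{\mathscr B}\def\T{\mathscr T}
\DeclareMathOperator{\Ent}{Ent}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\hsn}[1]{\|#1\|_{\mathrm{HS}}}

\title{\bf Dimension-Free Harnack Inequalities for Stochastic (Partial) Differential Equations with Measurable Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A H\"older estimate of Krylov--Safonov type, Wang's Harnack inequality and the log-Harnack inequality are proved for stochastic differential equations whose coefficients are merely measurable. The constants do not depend on the dimension, provided the diffusion matrix is uniformly positive and stays at a bounded, not necessarily small, Hilbert--Schmidt distance from the identity. No Schatten norm of order $r>2$ suffices. The results extend to equations on Hilbert spaces. In the proof, an optimal partial coupling with a Gaussian measure takes the place of covering arguments.
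\end{abstract}

\section{Introduction}

Let $B(t)$ be a Brownian motion on $\R^d$ and let $A\le0$ be a symmetric matrix, possibly zero. We study the stochastic differential equation (SDE)
\begin{equation}\label{sde}
\d X(t)=\{AX(t)+b(t,X(t))\}\d t+\si(t,X(t))\d B(t)
\end{equation}
with Borel coefficients $b$ and $\si$. Writing $P_Tf(x)=\E f(X^x(T))$, we ask for the Harnack inequality with power $p>1$,
\begin{equation}\label{H}
(P_Tf(y))^p\le P_Tf^p(x)\,\e^{\Phi_p(T,x,y)},\qquad f\ge0,
\end{equation}
and for the log-Harnack inequality
\begin{equation}\label{LH}
P_T\log f(y)\le\log P_Tf(x)+\Phi(T,x,y),\qquad f\ge1.
\end{equation}
They go back to Wang \cite{W97} and R\"ockner and Wang \cite{RW}. Their merit is that they can hold uniformly in $d$, whereas the classical Harnack inequality can fail in infinite dimensions even for Ornstein--Uhlenbeck processes \cite{BG}.

For multiplicative noise, Wang \cite{W11} proved \eqref{LH} under ellipticity and a semi-Lipschitz condition. He obtained \eqref{H} for large $p$ when, in addition, $\si$ has bounded oscillation. Shao, Wang and Yuan \cite{SWY} weakened the regularity of $\si$ to
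\begin{equation}\label{swy}
\hsn{\si(t,x)-\si(t,y)}^2\le K|x-y|^2u(|x-y|^2),\qquad\int_0^1\ff{\d s}{su(s)}=\infty,
\end{equation}
with a similar one-sided condition on the drift. Much rougher drifts were treated later for weakly differentiable $\si$, see \cite{LLW,HW}. For Lipschitz noise coefficients on Hilbert spaces see \cite{RW,Zh,WZ}. Coupling by reflection \cite{LR} gives dimension-free gradient estimates under a square Dini condition \cite{PW}, but that method needs the local oscillation of $\si$ to be small compared with the ellipticity constant.

In a fixed dimension, on the other hand, Krylov and Safonov \cite{KS} showed that $P_Tf$ is H\"older continuous without any continuity of $\si$. Their proof relies on Lebesgue measure and on a covering lemma. Neither is available in infinite dimensions, and the constants degenerate as $d\to\infty$.

We show that one can dispense with continuity and with the dimension at the same time. Suppose that
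$$\si\si^*\ge\lambda I,\qquad\hsn{\si\si^*-I}\le L,\qquad|b|\le L$$
for arbitrary constants $\lambda,L>0$. Then the H\"older estimate, \eqref{H} for every $p>1$, and \eqref{LH} hold with constants independent of $d$ and $A$. For time-independent elliptic $\si$ and bounded drift, this means that the right side of the inequality in \eqref{swy} may be replaced by a constant of any size. To our knowledge this is the first dimension-free Krylov--Safonov theorem without a smallness condition. Our drift is linear up to a bounded measurable term; the nonlinear monotone drifts allowed in \cite{W11,SWY} are not covered.

The key step compares the law $\mu_t$ of an It\^o process with a Gaussian measure $\ga_t$. For each level $\ell>0$ we couple as much as possible of $\mu_t$ with $\ell\ga_t$, at minimal quadratic cost. The set where mass actually moves plays the part of the Calder\'on--Zygmund cubes at level $\ell$. Differentiating the cost in time gives a reverse entropy inequality on this set.

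Several ingredients are borrowed. Optimal partial transport is developed in \cite{CM,Fi}, and the saturation structure that we use is known from Wasserstein projections \cite{DMSV}. The use of a saturated set in place of cubes is familiar from the rising sun lemma and from partial balayage. The Jacobian computation follows the transport proofs of Gaussian inequalities \cite{OV,CE,FU}. Mooney \cite{Mo} proved the elliptic Krylov--Safonov theorem in fixed dimension by convex analysis, without coverings. To reach all $p>1$ we use Widman's hole filling \cite{Wi}, in the spirit of the reverse H\"older argument for Hamilton--Jacobi equations in \cite{CC}.

Section 2 treats SDEs and Section 3 treats equations on Hilbert spaces. Section 4 contains the two facts on partial couplings that are needed in Section 2.

\section{SDEs with measurable coefficients}

For a positive definite matrix $a$ with eigenvalues $a_i$, let
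$$\kappa(a)=\sum_i(a_i-1-\log a_i)=\tr a-d-\log\det a.$$
This is twice the relative entropy of $N(0,a)$ with respect to $N(0,I)$. The function $\kappa$ is convex, and
\begin{equation}\label{kap}
\hsn{a^{1/2}-I}^2\le\kappa(a)\le\tr(a+a^{-1}-2I)\le\|a^{-1}\|\,\hsn{a-I}^2.
\end{equation}
Moreover, $\kappa(a)\le K$ implies $\e^{-K-1}I\le a\le(1+\sqrt K)^2I$. For $T>0$ and $K\ge1$ put
$$\Gamma_T(K)=\Big\{(a,b):\ \kappa(a)+\big\<(\tfrac1{4T}I-A)^{-1}b,b\big\>\le K\Big\}.$$
This set is convex and compact, it grows as $T$ decreases, and it contains every pair with $\kappa(a)+4T|b|^2\le K$. Our only assumption is the following.

\begin{itemize}
\item[{\bf (H)}] $(\si\si^*(t,x),b(t,x))\in\Gamma_T(K)$ for all $(t,x)\in[0,T]\times\R^d$.
\end{itemize}

Weak uniqueness need not hold under {\bf (H)}. By a \emph{Markov solution} we mean a family of Borel probability kernels $\mu^x_{s,t}$, $0\le s\le t\le T$, satisfying the Chapman--Kolmogorov equations, such that $(\mu^x_{s,t})_{t\in[s,T]}$ are the marginals of some weak solution of \eqref{sde} with $X(s)=x$. Markov solutions exist by Krylov's selection theorem \cite{Kr}, applied to $\e^{-tA}X(t)$. We write $P_{s,t}f(x)=\mu^x_{s,t}(f)$, $P_t=P_{0,t}$ and $\mu^x_t=\mu^x_{0,t}$.

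\begin{thm}\label{main}
Assume {\bf (H)}. There are constants $\alpha\in(0,1)$ and $C$ depending only on $K$, and $C_p$ depending only on $K$ and $p$, such that the following hold for every Markov solution. Here $x,y\in\R^d$, $\varrho=|x-y|/\sqrt T$ and $f\in\B_b(\R^d)$.
\begin{itemize}
\item[$(1)$] If $0\le f\le1$, then $|P_Tf(x)-P_Tf(y)|\le2\varrho^\alpha$.
\item[$(2)$] If $f\ge0$ and $p>1$, then
$$(P_Tf(y))^p\le P_Tf^p(x)\exp\big[C_p(\varrho^\alpha+\varrho^2)\big].$$
\item[$(3)$] If $f\ge1$, then $P_T\log f(y)\le\log P_Tf(x)+C(\varrho^\alpha+\varrho^2)$.
\end{itemize}
\end{thm}

In a fixed dimension, {\bf (H)} holds for all bounded measurable coefficients with $\si\si^*$ uniformly positive. The term $\varrho^\alpha$ reflects the fact that only H\"older regularity can be expected for such coefficients, cf.\ \cite{Sa}.

To compare with \eqref{swy}, let $A=0$ and let $\si$ be independent of time, with $|\si(x)\xi|\ge\lambda|\xi|$ and $\hsn{\si(x)-\si(y)}\le L$. For $S=\si(0)^{-1}\si(x)$, \eqref{kap} gives
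$$\kappa(SS^*)\le\hsn{S-(S^{-1})^*}^2\le4L^2/\lambda^2.$$
So the theorem applies to $\si(0)^{-1}X$ with $K=1+4(L^2+T\|b\|_\infty^2)/\lambda^2$.

\subsection{A partial coupling and density estimates}

Call a continuous process $X$ \emph{admissible} on $[0,T]$ if
$$X(t)=x+\int_0^t(AX(s)+b_s)\d s+M(t),\qquad\<M\>(t)=\int_0^ta_s\d s,$$
where $M$ is a continuous martingale with $M(0)=0$, and $(a_t,b_t)$ is progressively measurable with values in $\Gamma_T(K)$. No Markov property is required, so solutions of functional SDEs are included. With the Brownian motion $W=\int a^{-1/2}\d M$ we have
\begin{equation}\label{mild}
X(t)=\e^{tA}x+\int_0^t\e^{(t-s)A}\big(b_s\d s+a_s^{1/2}\d W(s)\big).
\end{equation}
For $(a,b)=(I,0)$ the law of $X(t)$ is
$$\ga_t^x=N(\e^{tA}x,\Sigma_t),\qquad\Sigma_t=\int_0^t\e^{2sA}\d s.$$
Diagonalizing $A$ and using $\e^r-1\ge r$, one finds
\begin{equation}\label{Sig}
\Sigma_t\le tI,\qquad\Sigma_t^{-1}+2A=\e^{2tA}\Sigma_t^{-1}\le t^{-1}I.
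\end{equation}

Put
$$\delta=\ff{\log(1+\e^{-K}/2)}{4(K+3)}.$$
For probability measures $\mu,\ga$, let $D(\mu|\ga)=\ga(\rho^{1+\delta}+\rho^{-\delta})$ if $\mu=\rho\ga$, and $D(\mu|\ga)=\infty$ if $\mu\not\ll\ga$. The function $r^{1+\delta}+r^{-\delta}$ is convex and superlinear. Hence $D\ge2$, and $D$ is jointly convex and jointly lower semicontinuous for weak convergence, also on a separable Hilbert space \cite[\S9.4]{AGS}.

\begin{thm}\label{dens}
There is a constant $C_0$ depending only on $K$ such that the marginals $\mu_t$ of every admissible process starting at $x$ satisfy
$$\ff1T\int_0^TD(\mu_t|\ga_t^x)\,\d t\le C_0.$$
\end{thm}

The bound on $\rho^{1+\delta}$ is a dimension-free Krylov estimate, and the bound on $\rho^{-\delta}$ is a dimension-free growth lemma. The time average is needed, since $\mu_t$ can be singular at a given time even for $d=1$, see \cite{FK}.

We begin with three reductions. First, passing to $T^{-1/2}(X(Tt)-\e^{TtA}x)$ and replacing $A$ by $TA$, we may take $T=1$ and $x=0$.

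Second, we may assume that $(a_t,b_t)$ is continuous in $t$. Indeed, extend it by $(I,0)$ to $t<0$ and replace it in \eqref{mild} by its average over $[t-1/n,t]$. The new processes are admissible by convexity, and they converge to $X(t)$ in $L^2$ for each $t$. The estimate passes to the limit by lower semicontinuity and Fatou's lemma.

Third, fix $\vv\in(0,1)$ and an independent random variable $\xi$ with law $\ga_\vv^0$. Until the end of the proof of Theorem \ref{dens}, let
$$\mu_t=\text{law of }X(t)+\e^{tA}\xi,\qquad\ga_t=\ga^0_{t+\vv},\qquad\rho_t=\d\mu_t/\d\ga_t.$$
By lower semicontinuity again, it suffices to bound $\int_0^1D(\mu_t|\ga_t)\d t$ uniformly in $\vv$. Note that $\mu_0=\ga_0$.

We identify measures with their Lebesgue densities. If $g_t$ is the density of $\e^{tA}\xi$, then $\mu_t(x)=\E g_t(x-X(t))$. Define
$$(\bar a,\bar b)(t,x)=\mu_t(x)^{-1}\,\E\big[(a_t,b_t)\,g_t(x-X(t))\big].$$
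This pair lies in $\Gamma_1(K)$ by convexity, and It\^o's formula gives
\begin{equation}\label{FP}
\partial_t\mu_t=\ff12\sum_{i,j}\partial_i\partial_j(\bar a_{ij}\mu_t)-\dv\big((Ax+\bar b)\mu_t\big).
\end{equation}
Since $X(t)$ has Gaussian tails, the functions $\mu_t,\bar a\mu_t,\bar b\mu_t$ and their first two space derivatives are continuous in $(t,x)$ and bounded by $c\,\e^{-|x|^2/c}$. Also $\mu_t(x)\ge c^{-1}\e^{-c|x|^2}$. The constant $c$ may depend on $d,A,\vv$ and $K$; it serves only to justify the computations.

For finite measures $\nu_0,\nu_1$ with total masses $|\nu_0|,|\nu_1|$, a \emph{partial coupling} is a measure $\pi$ on $\R^d\times\R^d$ of mass $|\nu_0|\land|\nu_1|$ whose marginals are dominated by $\nu_0$ and $\nu_1$ respectively. Let
\begin{equation}\label{T}
\T(\nu_0,\nu_1)=\inf_\pi\int|x-y|^2\pi(\d x,\d y).
\end{equation}
For $\ell>0$, $\ell\ne1$, put
$$G(t)=\T(\mu_t,\ell\ga_t),\qquad h(r)=r(K+1-\log r)-1.$$
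Then $G\ge0$ and $G(0)=0$, and $G$ is continuous by Lemma \ref{cont}.

\begin{lem}\label{key}
For every $t\in(0,1]$ there is an open set $U\subset\R^d$ such that $(1-\ell)(\rho_t-\ell)\ge0$ a.e.\ outside $U$, and
$$\limsup_{s\uparrow t}\ff{G(t)-G(s)}{t-s}\le\Big(\ff1{2(t+\vv)}+\ff14\Big)G(t)+\ell\int_Uh(\rho_t/\ell)\,\d\ga_t.$$
\end{lem}

\begin{proof}
Take $U,\varphi,\psi$ from Theorem \ref{PT} for $\nu_0=\mu_t$ and $\nu_1=\ell\ga_t$. The first assertion is contained in part (2) of that theorem. By part (4),
$$G(s)\ge\Psi(s):=2\ell\ga_s(\psi)-2\mu_s(\varphi),$$
with equality at $s=t$. So the upper limit is at most $\Psi'(t)$.

Let $Q=\Sigma_{t+\vv}^{-1}$, so that $2\partial_t\ga_t=-\dv((2Ay+Qy)\ga_t)$. Since $\varphi+|\cdot|^2/2$ is convex, the distributional Hessian of $\varphi$ dominates its Aleksandrov Hessian $\nabla^2\varphi$. Hence
$$\int\varphi\sum_{i,j}\partial_i\partial_j(\bar a_{ij}\mu_t)\,\d x\ge\int\tr(\bar a\nabla^2\varphi)\,\d\mu_t.$$
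To see this, first multiply $\bar a\mu_t$ by a cutoff function. Then remove the cutoff, using the quadratic growth of $\varphi$ on the left and Fatou's lemma with $\nabla^2\varphi\ge-I$ on the right. By \eqref{FP},
$$\Psi'(t)\le\ell\int\<\nabla\psi,2Ay+Qy\>\d\ga_t-\int\big\{\tr(\bar a\nabla^2\varphi)+2\<\nabla\varphi,Ax+\bar b\>\big\}\d\mu_t.$$
Both integrands vanish a.e.\ outside $U$. Write $z=\nabla\varphi(x)$ and substitute $y=x+z$ in the first integral. By Theorem \ref{PT}(3),
\begin{equation}\label{der}
\Psi'(t)\le\int_U\big\{2\<Az,z\>-2\<\bar b,z\>+\<Qy,z\>-\tr(\bar a\nabla^2\varphi)\big\}\d\mu_t.
\end{equation}

On $U$, the Jacobian equation $\mu_t(x)=\ell\ga_t(y)\det(I+\nabla^2\varphi)$ reads
$$\log(\rho_t/\ell)=\log\det(I+\nabla^2\varphi)-\<Qy,z\>+\tfrac12\<Qz,z\>.$$
The inequality $\log\det(\bar aS)\le\tr(\bar aS)-d$, with $S=I+\nabla^2\varphi>0$, gives
$$\log\det(I+\nabla^2\varphi)\le\kappa(\bar a)+\tr(\bar a\nabla^2\varphi).$$
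This is where the dimension cancels. Together with \eqref{Sig}, the last two displays yield
$$\<Qy,z\>-\tr(\bar a\nabla^2\varphi)\le\kappa(\bar a)-\log(\rho_t/\ell)+\ff{|z|^2}{2(t+\vv)}-\<Az,z\>.$$
In addition,
$$-2\<\bar b,z\>\le\tfrac14|z|^2-\<Az,z\>+\<(\tfrac14I-A)^{-1}\bar b,\bar b\>.$$
Insert these bounds in \eqref{der}. Since $(\bar a,\bar b)\in\Gamma_1(K)$ and $\int_U|z|^2\d\mu_t=G(t)$, we obtain
$$\Psi'(t)\le\Big(\ff1{2(t+\vv)}+\ff14\Big)G(t)+\int_U\big\{K-\log(\rho_t/\ell)\big\}\d\mu_t.$$
The last integral equals $\ell\int_Uh(\rho_t/\ell)\d\ga_t$, because $\mu_t(U)=\ell\ga_t(U)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dens}]
Let $R=\e^{K+3}$. Elementary calculus gives $h(1)=K$ and
\begin{equation}\label{hb}
h(r)\le\e^K\land(Kr)\ \ (r>0),\qquad h(r)\le-\tfrac12\ \ (r\le R^{-1}),\qquad h(r)\le-2r\ \ (r\ge R).
\end{equation}
Define a continuous function $\tilde h$ as follows.
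\begin{itemize}
\item If $\ell<1$, let $\tilde h=h$ on $(0,1]$ and $\tilde h=h^+$ on $[1,\infty)$.
\item If $\ell>1$, let $\tilde h=h^+$ on $(0,1]$ and $\tilde h(r)=h(r)\lor(-2r)$ on $[1,\infty)$.
\end{itemize}
In both cases $\tilde h\ge h$, and $\tilde h(\rho_t/\ell)\ge0$ a.e.\ outside $U$. So the integral in Lemma \ref{key} is at most $\ga_t(\tilde h(\rho_t/\ell))$, which is continuous in $t$ by dominated convergence.

Let $w(t)=(t+\vv)^{-1/2}\e^{-t/4}$. By Lemma \ref{key}, the continuous function
$$w(t)G(t)-\ell\int_0^tw(s)\,\ga_s(\tilde h(\rho_s/\ell))\,\d s$$
has non-positive upper left derivative at every point of $(0,1]$, so it is non-increasing. As $G(0)=0\le G(1)$, we get
\begin{equation}\label{pos}
\int_0^1w(t)\,\ga_t(\tilde h(\rho_t/\ell))\,\d t\ge0.
\end{equation}
By \eqref{hb},
\begin{align*}
\tilde h(r)&\le\e^K1_{\{R^{-1}<r\le R\}}-\tfrac121_{\{r\le R^{-1}\}}&&\text{if }\ell<1,\\
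\tilde h(r)&\le Kr1_{\{R^{-1}<r\le R\}}-2r1_{\{r>R\}}&&\text{if }\ell>1.
\end{align*}
Set
$$N_1(\ell)=\int_0^1w(t)\ga_t(\rho_t\le\ell)\,\d t,\qquad N_2(\ell)=\int_0^1w(t)\mu_t(\rho_t>\ell)\,\d t.$$
Then \eqref{pos} gives
\begin{align*}
\tfrac12N_1(\ell/R)&\le\e^K\{N_1(\ell R)-N_1(\ell/R)\},&&\ell<1,\\
2N_2(\ell R)&\le K\{N_2(\ell/R)-N_2(\ell R)\},&&\ell>1.
\end{align*}
Since $R^{4\delta}=1+\e^{-K}/2\le1+2/K$ and $N_1,N_2\le\int_0^1w\le2$, iteration yields
$$N_1(R^{-2n})\le2R^{-4\delta n},\qquad N_2(R^{2n})\le2R^{-4\delta n},\qquad n\ge0.$$
Finally, $w\ge\ff12$ and $D(\mu_t|\ga_t)=\mu_t(\rho_t^\delta)+\ga_t(\rho_t^{-\delta})$. Therefore
$$\int_0^1D(\mu_t|\ga_t)\,\d t\le8+8\sum_{n\ge0}R^{2\delta(n+1)}R^{-4\delta n}=:C_0<\infty.\qedhere$$
\end{proof}

We also need a transport estimate. Let $\Ent(\nu|\mu)$ denote relative entropy and $W_2$ the quadratic Wasserstein distance. We shall repeatedly use the entropy inequality
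\begin{equation}\label{Y}
\nu(g)\le\Ent(\nu|\mu)+\log\mu(\e^g).
\end{equation}

\begin{lem}\label{tra}
There is a constant $C_1\ge1$ depending only on $K$ such that, if $\mu_t$ is the marginal at time $t\in(0,T]$ of an admissible process starting at $x$, then every probability measure $\nu$ satisfies
$$W_2(\nu,\ga_t^x)^2\le C_1t\,\{1+\Ent(\nu|\mu_t)\}.$$
\end{lem}

\begin{proof}
By \eqref{mild}, $X(t)=Z+V+N(t)$, where $Z=\e^{tA}x+\int_0^t\e^{(t-s)A}\d W(s)$ has law $\ga_t^x$, and
$$V=\int_0^t\e^{(t-s)A}b_s\d s,\qquad N(r)=\int_0^r\e^{(t-s)A}(a_s^{1/2}-I)\d W(s).$$
For $m\ge0$ we have $\int_0^t\e^{-2ms}(m+\ff1{4T})\d s\le1$. So the Cauchy--Schwarz inequality in an eigenbasis of $A$ gives $|V|^2\le Kt$.

By \eqref{kap} and It\^o's formula,
$$\E|N(r)|^{2n}\le n(2n-1)K\int_0^r\E|N(s)|^{2n-2}\d s.$$
Hence $\E|N(t)|^{2n}\le(2n-1)!!\,(Kt)^n$, and $\E\exp[|N(t)|^2/(4Kt)]\le\sqrt2$.

We may assume $\nu=g\mu_t$. Let $\mathbb Q=g(X(t))\mathbb P$. Under $\mathbb Q$ the law of $X(t)$ is $\nu$, and $\Ent(\mathbb Q|\mathbb P)=\Ent(\nu|\mu_t)$. By \eqref{Y},
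$$\E_{\mathbb Q}|N(t)|^2\le4Kt\{1+\Ent(\nu|\mu_t)\}.$$
Let $\nu'$ be the law of $Z$ under $\mathbb Q$. Talagrand's Gaussian inequality \cite{Ta} and $\Sigma_t\le tI$ give
$$W_2(\nu',\ga_t^x)^2\le2t\Ent(\nu'|\ga_t^x)\le2t\Ent(\nu|\mu_t).$$
The triangle inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{pf}

Below, $C_2,C_3,\dots$ depend only on $K$. Let $q=1+\delta^{-1}$ and
$$\Lambda^x_{s,t}=\delta^{-1}\log D(\mu^x_{s,t}|\ga^x_{t-s})\ge0.$$
This is measurable in $(x,t)$, because $\mu^x_{s,t}$ is Borel in $x$ and weakly continuous in $t$. Theorem \ref{dens} and Jensen's inequality give
\begin{equation}\label{Lam}
\int_s^{s+\tau}\Lambda^x_{s,t}\,\d t\le C_2\tau,\qquad0\le s<s+\tau\le T.
\end{equation}
For $\mu\ll\ga$ and $\theta>0$, applying \eqref{Y} to $g=\theta\log(\d\mu/\d\ga)$ shows that
$$\Ent(\nu|\ga)\le(1+\theta^{-1})\Ent(\nu|\mu)+\theta^{-1}\log\mu\big((\d\mu/\d\ga)^\theta\big).$$
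Consequently, for every probability measure $\nu$,
\begin{align}
\Ent(\nu|\ga^x_{t-s})&\le q\Ent(\nu|\mu^x_{s,t})+\Lambda^x_{s,t},\label{e1}\\
\Ent(\nu|\mu^x_{s,t})&\le q\Ent(\nu|\ga^x_{t-s})+\Lambda^x_{s,t},\label{e2}\\
\Ent(\nu|\ga^x_t)&\le2\Ent(\nu|\ga^y_t)+|x-y|^2/t.\label{e3}
\end{align}
In \eqref{e3} we took $\theta=1$, and used $\log\ga_t^y(\d\ga_t^y/\d\ga_t^x)=|\Sigma_t^{-1/2}\e^{tA}(x-y)|^2$ and \eqref{Sig}.

Apply \eqref{e2}, \eqref{e3} and \eqref{e1} in turn, and choose $t$ by means of \eqref{Lam}. We find that for all $x,y$ and $0\le s<s+\tau\le T$ there is $t\in[s+\tau/2,s+\tau]$ with
\begin{equation}\label{e4}
\Ent(\nu|\mu^x_{s,t})\le2q^2\Ent(\nu|\mu^y_{s,t})+C_3(1+|x-y|^2/\tau)\quad\text{for all }\nu.
\end{equation}

\medskip\noindent{\bf (a) The H\"older estimate.}
Let $|x-y|\le r$ and $s+r^2\le T$. Take $t$ from \eqref{e4} with $\tau=r^2$. Then $\Ent(\mu^y_{s,t}|\mu^x_{s,t})\le2C_3$. By the Bretagnolle--Huber inequality $|\mu\land\nu|\ge\ff12\e^{-\Ent(\nu|\mu)}$, the measures $\mu^x_{s,t}$ and $\mu^y_{s,t}$ have a common part of mass $c:=\ff12\e^{-2C_3}$. Removing it, we obtain probability measures $\mu'\le2\mu^x_{s,t}$ and $\mu''\le2\mu^y_{s,t}$ such that
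\begin{equation}\label{cpl}
\mu^x_{s,t}-\mu^y_{s,t}=(1-c)(\mu'-\mu''),\qquad W_2(\mu',\mu'')\le C_4r.
\end{equation}
The last bound follows from Lemma \ref{tra} and $W_2(\ga^x_{t-s},\ga^y_{t-s})\le r$.

Choose $\beta\in(0,1)$ so small that $\theta_0:=(1-c)\{\sqrt2(C_4+1)\}^\beta<1$. For $0\le f\le1$ and $\vv>0$, let $u_s=P_{s,T}f$ and
$$S=\sup_{s<T,\ x,y}\ff{(T-s)^{\beta/2}|u_s(x)-u_s(y)|}{(|x-y|+\vv)^\beta}<\infty.$$
Put $r=|x-y|+\vv$. If $2r^2>T-s$, the quotient is at most $2^{\beta/2}$. Otherwise \eqref{cpl} holds with $T-t\ge(T-s)/2$, and Jensen's inequality gives
$$|u_s(x)-u_s(y)|=(1-c)|\mu'(u_t)-\mu''(u_t)|\le\ff{(1-c)S(C_4r+\vv)^\beta}{(T-t)^{\beta/2}}\le\ff{\theta_0Sr^\beta}{(T-s)^{\beta/2}}.$$
Thus $S\le2^{\beta/2}\lor(\theta_0S)$, whence $S\le2^{\beta/2}$. Letting $\vv\downarrow0$ gives
\begin{equation}\label{hol}
|P_Tf(x)-P_Tf(y)|\le1\land(\sqrt2\varrho)^\beta.
\end{equation}
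This implies (1) with $\alpha=\beta/2$.

\medskip\noindent{\bf (b) Decay of entropy at small times.}
Fix $y$ and a bounded $f$ with $\inf f>0$. Let $u_t=P_{t,T}f$ and
$$\nu^z_{r,t}=\ff{u_t}{u_r(z)}\,\mu^z_{r,t},\qquad\nu_t=\nu^y_{0,t},\qquad J(t)=\Ent(\nu_t|\mu_t^y)=\nu_t(\log u_t)-\log u_0(y).$$
The Chapman--Kolmogorov equations give, for $r\le t$,
\begin{equation}\label{chain}
\nu_t=\int\nu^z_{r,t}\,\nu_r(\d z),\qquad J(t)-J(r)=\int\Ent(\nu^z_{r,t}|\mu^z_{r,t})\,\nu_r(\d z).
\end{equation}
In particular, the finite function $J$ is non-decreasing.

Let $\eta=1/(8qC_1)$, $\tau\in(0,T]$, $r=\eta\tau$ and $t\in[\tau/2,\tau]$, so that $t-r\ge\tau/4$. Let $\pi$ be a $W_2$-optimal coupling of $\nu_r$ and $\ga_r^y$. Note that $\ga_t^y=\int\ga^{z'}_{t-r}\ga_r^y(\d z')$. By the joint convexity of entropy, followed by \eqref{e3}, \eqref{e1}, \eqref{chain} and Lemma \ref{tra},
\begin{align*}
\Ent(\nu_t|\ga_t^y)&\le\int\Ent(\nu^z_{r,t}|\ga^{z'}_{t-r})\,\pi(\d z,\d z')\\
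&\le2q\{J(\tau)-J(r)\}+2\int\Lambda^z_{r,t}\,\nu_r(\d z)+4C_1\eta\{1+J(r)\}.
\end{align*}
On the other hand, \eqref{e2} gives $J(r)\le J(t)\le q\Ent(\nu_t|\ga_t^y)+\Lambda^y_{0,t}$. Averaging over $t\in[\tau/2,\tau]$ and using \eqref{Lam}, we obtain
$$\tfrac12J(\eta\tau)\le2q^2\{J(\tau)-J(\eta\tau)\}+C_5.$$
Thus $J(\eta\tau)\le\theta_1J(\tau)+C_5$ with $\theta_1=4q^2/(1+4q^2)<1$. Iterating,
\begin{equation}\label{dec}
J(\eta^nT)\le\theta_1^nJ(T)+C_6,\qquad n\ge0.
\end{equation}

\medskip\noindent{\bf (c) The Harnack inequalities.}
Given $p>1$, choose $n$ with $2q^2\theta_1^n\le p-1$. Take $t$ from \eqref{e4} with $s=0$ and $\tau=\eta^nT$. By \eqref{dec},
\begin{equation}\label{early}
\Ent(\nu_t|\mu_t^x)\le(p-1)J(T)+C_7(1+\eta^{-n}\varrho^2).
\end{equation}
Inequality \eqref{Y} with $g=p\log f$ and $\nu=\nu^z_{t,T}$ gives
$$\log P_{t,T}f^p(z)\ge p\log u_t(z)+(p-1)\Ent(\nu^z_{t,T}|\mu^z_{t,T}).$$
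Using \eqref{Y} once more, and then \eqref{chain} and \eqref{early}, we arrive at
\begin{equation}\label{rough}
\begin{split}
\log P_Tf^p(x)&\ge\nu_t(\log P_{t,T}f^p)-\Ent(\nu_t|\mu_t^x)\\
&\ge p\log P_Tf(y)+J(t)+(p-1)J(T)-\Ent(\nu_t|\mu_t^x)\\
&\ge p\log P_Tf(y)-C_7(1+\eta^{-n}\varrho^2).
\end{split}
\end{equation}
The resulting inequality extends to all bounded $f\ge0$ by approximation. This proves (2) when $\varrho\ge1$.

Let now $\varrho<1$. Since \eqref{rough} holds for every $p>1$, duality shows that $g=\d\mu_T^y/\d\mu_T^x$ exists, and that each moment $\mu_T^x(g^m)$ is bounded in terms of $K$ and $m$. For $k=p/(p-1)$ we have $g^k-1\le k|g-1|^{1/2}g^{k-1/2}$. So by \eqref{hol},
$$\mu_T^x(g^k)\le1+k\,\mu_T^x(|g-1|)^{1/2}\mu_T^x(g^{2k-1})^{1/2}\le1+C(K,p)\varrho^\alpha.$$
H\"older's inequality $(P_Tf(y))^p\le P_Tf^p(x)\,\mu_T^x(g^k)^{p-1}$ completes the proof of (2).

Finally, for any $\varrho$, Jensen's inequality and the dual form of (2) with $p=2$ give
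$$\Ent(\mu_T^y|\mu_T^x)\le\log\mu_T^x(g^2)\le C(\varrho^\alpha+\varrho^2).$$
Assertion (3) now follows from \eqref{Y}.\qed

\subsection{Sharpness of the Hilbert--Schmidt condition}

All three assertions of Theorem \ref{main} fail if $\si\si^*-I$ is controlled only in a Schatten norm of order $r>2$, or in the operator norm. This remains so even if that norm is arbitrarily small.

\begin{prp}
Let $A=0$, $b=0$, $r\in(2,\infty)$ and $\vv\in(0,1)$. There exist a dimension $d$, a coefficient $\si$ smooth in $x$, points $x,y$ and a Borel set $O$ such that
$$\si\si^*\ge I,\quad\tr\big((\si\si^*-I)^r\big)\le\vv^r,\quad|x-y|=\vv,\quad P_11_O(x)\le\vv,\quad P_11_O(y)\ge1-\vv.$$
\end{prp}

\begin{proof}
Let $d=n+1$, with coordinates indexed by $0,\dots,n$. Choose $\tau\in(0,1)$ such that the event $\{\sup_{t\le\tau}|B_0(t)|\le\vv/3\}$ has probability at least $1-\vv/2$. Take a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,\vv/3]$ and $\chi=1$ on $[2\vv/3,\infty)$. Put $\eta=\vv n^{-1/r}$ and consider
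$$\d X_0=\d B_0,\qquad\d X_i=\big\{1+\eta1_{[0,\tau]}(t)\chi(X_0)\big\}^{1/2}\d B_i,\quad1\le i\le n.$$
Let $x=0$ and $y=(\vv,0,\dots,0)$. On the above event, given $B_0$, the variables $X_i(1)$, $i\ge1$, are independent centered Gaussians. Their variance is $1$ for the starting point $x$, and $1+\eta\tau$ for $y$. Let
$$O=\Big\{z:\ \ff1n\sum_{i\ge1}z_i^2>1+\ff{\eta\tau}2\Big\}.$$
By Chebyshev's inequality, both $P_11_O(x)$ and $1-P_11_O(y)$ are at most $\vv/2+32/(n\eta^2\tau^2)$. Since $r>2$, this is less than $\vv$ for large $n$.
\end{proof}

\section{SPDEs with measurable coefficients}

Let $\HH=\ell^2\subset\R^\N$, with standard basis $(e_k)$. Let $Ae_k=-m_ke_k$, where $m_k>0$ and $\sum_km_k^{-1}<\infty$. An example is the Dirichlet Laplacian on an interval, written in its eigenbasis. For a cylindrical Brownian motion $W$, consider
\begin{equation}\label{spde}
\d X(t)=\big\{AX(t)+(-A)^{1/2}F(X(t))\big\}\d t+a(X(t))^{1/2}\d W(t).
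\end{equation}
Every bounded drift has the form $(-A)^{1/2}F$ with $F$ bounded. We make the following assumption.

\begin{itemize}
\item[{\bf (A)}] The map $F:\HH\to\HH$ and the entries $a_{kl}$ are Borel. For each $x$, the operator $a(x)$ is symmetric and positive definite, $a(x)-I$ is Hilbert--Schmidt, and $\kappa(a(x))+|F(x)|^2\le K$.
\end{itemize}

Here $\kappa$ is defined through the eigenvalues, as before. A \emph{solution} starting at $x\in\HH$ is a continuous process in $\R^\N$ with $X(0)=x$ and $X(t)\in\HH$ a.s.\ for each $t$, such that
$$M_k(t)=X_k(t)-x_k-\int_0^t\big\{-m_kX_k(s)+\sqrt{m_k}F_k(X(s))\big\}\d s$$
are martingales with $\d\<M_k,M_l\>=a_{kl}(X)\d t$. A \emph{Markov solution} is a Markov semigroup $P_t$ on $\HH$ whose kernels $(\mu_t^x)_{t\ge0}$ are, for each $x$, the marginals of a solution starting at $x$. Define $\ga_t^x$ as in Section 2, and let $\ga=N(0,(-2A)^{-1})$.

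\begin{thm}\label{inf}
Assume {\bf (A)}.
\begin{itemize}
\item[$(1)$] Every solution satisfies the estimate of Theorem $\ref{dens}$, and every Markov solution satisfies $(1)$--$(3)$ of Theorem $\ref{main}$ on $\HH$. These hold for all $T>0$, with the same constants. In particular, every Markov solution is strong Feller.
\item[$(2)$] A Markov solution exists.
\item[$(3)$] Every Markov solution has a unique invariant probability measure $\mu$. It is equivalent to $\ga$, with $D(\mu|\ga)\le C_0$, and $\mu_t^x\to\mu$ in total variation for every $x$.
\end{itemize}
\end{thm}

\begin{proof}
For any solution,
$$X_k(t)=\e^{-m_kt}x_k+\int_0^t\e^{-m_k(t-s)}\big(\sqrt{m_k}F_k(X(s))\d s+\d M_k(s)\big).$$
Hence
\begin{equation}\label{tight}
\E X_k(t)^2\le3x_k^2+C(K)/m_k,\qquad t\ge0,\ k\ge1.
\end{equation}
So for fixed $x$ the marginals are tight in $\HH$, uniformly in $t$ and in the coefficients subject to {\bf (A)}. In particular they are weakly continuous in $t$.

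(1) Let $\Pi_n$ be the projection onto the first $n$ coordinates, and let $f_1,\dots,f_n$ be an orthonormal eigenbasis of $\Pi_na\Pi_n$ in $\R^n$. The function $j(r)=r-1-\log r$ is convex and non-negative. So, with $\Pi_na\Pi_n$ regarded as an $n\times n$ matrix,
\begin{equation}\label{proj}
\kappa(\Pi_na\Pi_n)=\sum_{i\le n}j(\<af_i,f_i\>)\le\sum_{i\le n}\<j(a)f_i,f_i\>\le\kappa(a).
\end{equation}
Thus $\Pi_nX$ is admissible in $\R^n$ on every $[0,T]$, with the same $K$. Apply Theorem \ref{dens} and Lemma \ref{tra} to $\Pi_nX$ and let $n\to\infty$. Both statements pass to $X$, because $D$ and $W_2$ are lower semicontinuous and entropy decreases under projection. Apart from these two statements, Subsection \ref{pf} uses only the Gaussian shift formula, the semigroup property of $\ga_t^x$ and general properties of entropy. It therefore applies on $\HH$ without change.

(2) Let $\xi$ have law $\ga$. For $\vv_n>0$ put $\xi_n(x)=\Pi_n(x+\vv_n\xi)+(I-\Pi_n)\xi$, and define
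$$a^{(n)}(x)=I-\Pi_n+\E\big[\Pi_na(\xi_n(x))\Pi_n\big],\qquad F^{(n)}(x)=\E\big[\Pi_nF(\xi_n(x))\big].$$
These are Lipschitz functions of $\Pi_nx$, and they satisfy {\bf (A)} by \eqref{proj} and convexity. For $\vv_n=0$, their entries with indices at most $n$ would be the conditional expectations of $a_{kl}$ and $F_k$ given $\Pi_n$, under $\ga$. By martingale convergence, we can therefore choose $\vv_n\downarrow0$ so that $a^{(n)}_{kl}\to a_{kl}$ and $F^{(n)}_k\to F_k$ in $L^2(\ga)$ for all $k,l$.

The equation with these coefficients splits into a Lipschitz SDE on $\R^n$ and independent Ornstein--Uhlenbeck processes. So it has a Markov solution $P_t^{(n)}$, with path laws $\mathbb P^{n,x}$. For fixed $x$ these laws are tight on $C([0,\infty);\R^\N)$, since each coordinate is tight. Let $\mathbb P^x$ be a limit point. By \eqref{tight}, the marginals converge weakly in $\HH$ along the same subsequence.

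By part (1), lower semicontinuity of $D$ and H\"older's inequality, the estimate
\begin{equation}\label{kry}
\E\int_0^T|g|(X(t))\,\d t\le(C_0T)^{1/(1+\delta)}\Big(\int_0^T\ga_t^x(|g|^q)\,\d t\Big)^{1/q},\qquad g\in\B_b(\HH),
\end{equation}
holds under every $\mathbb P^{n,x}$ and under $\mathbb P^x$. The Feldman--H\'ajek theorem gives $\ga_t^x\ll\ga$ for $t>0$. So the right side of \eqref{kry} tends to zero when $g\to0$ boundedly in $\ga$-measure.

Now consider the martingale problem for a smooth, compactly supported test function of finitely many coordinates. It involves finitely many entries $a_{kl},F_k$. Approximate each of them in $L^2(\ga)$ by a continuous cylindrical function with the same bound. By \eqref{kry}, substituting these functions for the coefficients causes an arbitrarily small error, both under $\mathbb P^x$ and under $\mathbb P^{n,x}$ for all large $n$. After the substitution one can pass to the weak limit. Hence $\mathbb P^x$ is the law of a solution of \eqref{spde}.

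It remains to obtain the semigroup property. Choose a subsequence along which $\mathbb P^{n,x}$ converges for all $x$ in a countable dense subset of $\HH$. By the uniform H\"older estimate and \eqref{tight}, the kernels of $P_t^{(n)}$ then converge weakly for every $x\in\HH$ and $t>0$. The limits $\mu_t^x$ are continuous in $x$, and they are the marginals of a solution by the preceding argument. For $f\in C_b(\HH)$, equicontinuity gives $P_s^{(n)}f\to P_sf$ uniformly on compact sets. By tightness we may pass to the limit in $P^{(n)}_{t+s}f=P_t^{(n)}P_s^{(n)}f$.

(3) The measures $T^{-1}\int_0^T\mu_t^0\d t$ are tight by \eqref{tight}. Any limit point $\mu$ as $T\to\infty$ is invariant, by the Feller property. Since $T^{-1}\int_0^T\ga_t^0\d t\to\ga$, part (1) together with the convexity and lower semicontinuity of $D$ gives $D(\mu|\ga)\le C_0$. Finally, by the H\"older estimate and dominated convergence,
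$$\|\mu_t^x-\mu\|_{\rm var}\le\int\|\mu_t^x-\mu_t^y\|_{\rm var}\,\mu(\d y)\to0\qquad(t\to\infty).$$
This also proves uniqueness.
\end{proof}

\section{Existence and structure of optimal partial couplings}

We prove the two facts about the cost \eqref{T} that were used in Section 2. They belong to the theory in \cite{CM,Fi,DMSV}; we derive the form that we need from two standard results.

\begin{itemize}
\item \emph{Kantorovich duality} \cite[Theorem 5.10]{Vi}. Take two finite measures of equal mass on Polish spaces, and a continuous cost with $0\le c(x,y)\le c_0(x)+c_1(y)$, where $c_0,c_1$ are integrable. Then there are an optimal coupling and integrable functions with
$$\varphi(x)=\sup_y\{\psi(y)-c(x,y)\},\qquad\psi(y)=\inf_x\{\varphi(x)+c(x,y)\},$$
such that $\psi(y)-\varphi(x)=c(x,y)$ almost everywhere for this coupling.
\item \emph{The Jacobian equation} \cite[Theorem 4.4]{Mc}. If the gradient of a convex function $v$ pushes a density $g_0$ forward to a density $g_1$, then $g_0=g_1(\nabla v)\det\nabla^2v$ holds $g_0$-a.e., where $\nabla^2v$ is the Aleksandrov Hessian.
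\end{itemize}

\begin{thm}\label{PT}
Let $\nu_0,\nu_1$ be densities on $\R^d$ with $|\nu_0|\ne|\nu_1|$ and
$$c^{-1}\e^{-c|x|^2}\le\nu_i(x)\le c\,\e^{-|x|^2/c},\qquad i=0,1,$$
for some $c>0$. Then there are an open set $U$ and locally Lipschitz functions $\varphi,\psi$ with the following properties.
\begin{itemize}
\item[$(1)$] The function $\varphi+|\cdot|^2/2$ is convex, and $\nabla\varphi,\nabla\psi$ grow at most linearly.
\item[$(2)$] Almost everywhere outside $U$,
$$\nabla\varphi=\nabla\psi=0,\qquad\nabla^2\varphi=0,\qquad(|\nu_0|-|\nu_1|)(\nu_0-\nu_1)\ge0.$$
\item[$(3)$] The map $S(x)=x+\nabla\varphi(x)$ pushes $1_U\nu_0$ forward to $1_U\nu_1$. Almost everywhere on $U$,
$$\nabla\psi(S)=\nabla\varphi,\qquad\nu_0=\nu_1(S)\det(I+\nabla^2\varphi).$$
\item[$(4)$] $\T(\nu_0,\nu_1)=\int_U|\nabla\varphi|^2\d\nu_0=2\nu_1(\psi)-2\nu_0(\varphi)$. If $\nu_0',\nu_1'$ have finite second moments and $|\nu_i'|=|\nu_i|$, then
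$$\T(\nu_0',\nu_1')\ge2\nu_1'(\psi)-2\nu_0'(\varphi).$$
\end{itemize}
\end{thm}

\begin{proof}
Suppose first that $|\nu_0|>|\nu_1|$. Add to the target space an isolated point $\partial$ of mass $|\nu_0|-|\nu_1|$. Use the cost $|x-y|^2/2$ for $y\in\R^d$, and the cost $0$ for $y=\partial$. Restricting couplings for this problem to $\R^d\times\R^d$ gives exactly the partial couplings.

Take $\varphi,\psi$ and an optimal coupling from Kantorovich duality, normalized by $\psi(\partial)=0$. Let $\pi$ be the restriction of the coupling to $\R^d\times\R^d$. The formulas for $\varphi$ and $\psi$ show that $0\le\psi\le\varphi$ on $\R^d$, and that $|\cdot|^2/2+\varphi$ and $|\cdot|^2/2-\psi$ are convex. These convex functions are finite a.e., hence everywhere. Let $U=\{\varphi>0\}$. Then $\varphi=\psi=0$ outside $U$, and only points outside $U$ are sent to $\partial$.

We have $\psi(y)-\varphi(x)\le|x-y|^2/2$ everywhere, with equality $\pi$-a.e. Both marginals of $\pi$ are absolutely continuous, so
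\begin{equation}\label{foc}
y-x=\nabla\varphi(x)=\nabla\psi(y)\qquad\pi\text{-a.e.}
\end{equation}
A point outside $U$ minimizes both $\varphi$ and $\psi$. Hence, for $\pi$-a.e.\ $(x,y)$, we have $x=y$ as soon as one of the two points lies outside $U$. It follows that $\pi$ is the sum of a coupling of $1_U\nu_0$ with $1_U\nu_1$ and of the diagonal measure with marginal $1_{U^c}\nu_1$. In particular, $\nu_1\le\nu_0$ a.e.\ outside $U$, and both marginals of $\pi$ dominate $\nu_0\land\nu_1$.

If $|\nu_0|<|\nu_1|$, apply this construction to $(\nu_1,\nu_0)$ to obtain $(\tilde\varphi,\tilde\psi)$. Put $\varphi=-\tilde\psi$ and $\psi=-\tilde\varphi$, and transpose $\pi$. The same conclusions hold, except that now $\varphi,\psi\le0$, the diagonal part has marginal $1_{U^c}\nu_0$, and $\nu_0\le\nu_1$ a.e.\ outside $U$.

In both cases, (3) follows from \eqref{foc} and the Jacobian equation. At a density point of $U^c$ where $\varphi$ has a second order expansion, that expansion must vanish. This completes the proof of (2).

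For the growth in (1), let $x$ be a point of differentiability of $\varphi$ with $S(x)\ne0$. Let $O$ be the unit ball centered at $x+2S(x)/|S(x)|$. By monotonicity of $S$, for a.e.\ $x'\in O$,
$$3|S(x')|\ge\<S(x'),x'-x\>\ge\<S(x),x'-x\>\ge|S(x)|.$$
Hence $(\nu_0\land\nu_1)(O)\le\nu_1(\{y:|y|\ge|S(x)|/3\})$. The Gaussian bounds now give $|S(x)|\le c'(1+|x|)$. The same argument applies to the monotone map $y-\nabla\psi(y)$.

The equalities in (4) follow from the optimality and the structure of $\pi$. Let $\pi'$ be a partial coupling of $\nu_0',\nu_1'$, with marginals $\pi_0',\pi_1'$. Then
$$\tfrac12\int|x-y|^2\d\pi'\ge\pi_1'(\psi)-\pi_0'(\varphi)\ge\nu_1'(\psi)-\nu_0'(\varphi).$$
The last step uses $\pi_1'=\nu_1'$ and $\varphi\ge0$ in the first case, and $\pi_0'=\nu_0'$ and $\psi\le0$ in the second.
\end{proof}

\begin{lem}\label{cont}
If $\nu_i,\nu_i'$ have finite second moments and $|\nu_i|=|\nu_i'|$ for $i=0,1$, then
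$$\big|\T(\nu_0,\nu_1)^{1/2}-\T(\nu_0',\nu_1')^{1/2}\big|\le W_2(\nu_0,\nu_0')+W_2(\nu_1,\nu_1').$$
\end{lem}

\begin{proof}
Disintegrate a $W_2$-optimal coupling of $\nu_i$ and $\nu_i'$ as $\nu_i(\d x)k_i(x,\d x')$. Moving the two coordinates of a partial coupling of $\nu_0,\nu_1$ by the kernels $k_0,k_1$ produces a partial coupling of $\nu_0',\nu_1'$. The $L^2$ norm of the displacement made by $k_i$ is at most $W_2(\nu_i,\nu_i')$. The claim follows from Minkowski's inequality and symmetry.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed., Birkh\"auser, 2008.
\bibitem{BG} R. F. Bass, M. Gordina, Harnack inequalities in infinite dimensions, \emph{J. Funct. Anal.} 263 (2012), 3707--3740.
\bibitem{CM} L. A. Caffarelli, R. J. McCann, Free boundaries in optimal transport and Monge--Amp\`ere obstacle problems, \emph{Ann. of Math.} 171 (2010), 673--730.
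\bibitem{CC} P. Cannarsa, P. Cardaliaguet, H\"older estimates in space-time for viscosity solutions of Hamilton--Jacobi equations, \emph{Comm. Pure Appl. Math.} 63 (2010), 590--629.
\bibitem{CE} D. Cordero-Erausquin, Some applications of mass transport to Gaussian-type inequalities, \emph{Arch. Ration. Mech. Anal.} 161 (2002), 257--269.
\bibitem{DMSV} G. De Philippis, A. R. M\'esz\'aros, F. Santambrogio, B. Velichkov, BV estimates in optimal transportation and applications, \emph{Arch. Ration. Mech. Anal.} 219 (2016), 829--860.
\bibitem{FK} E. B. Fabes, C. E. Kenig, Examples of singular parabolic measures and singular transition probability densities, \emph{Duke Math. J.} 48 (1981), 845--856.
\bibitem{FU} D. Feyel, A. S. \"Ust\"unel, Monge--Kantorovitch measure transportation and Monge--Amp\`ere equation on Wiener space, \emph{Probab. Theory Related Fields} 128 (2004), 347--385.
\bibitem{Fi} A. Figalli, The optimal partial transport problem, \emph{Arch. Ration. Mech. Anal.} 195 (2010), 533--560.
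\bibitem{HW} X. Huang, F.-Y. Wang, Distribution dependent SDEs with singular coefficients, arXiv:1805.01682.
\bibitem{Kr} N. V. Krylov, On the selection of a Markov process from a system of processes and the construction of quasi-diffusion processes, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 37 (1973), 691--708.
\bibitem{KS} N. V. Krylov, M. V. Safonov, A certain property of solutions of parabolic equations with measurable coefficients, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 44 (1980), 161--175.
\bibitem{LLW} H. Li, D. Luo, J. Wang, Harnack inequalities for SDEs with multiplicative noise and non-regular drift, arXiv:1310.4382.
\bibitem{LR} T. Lindvall, L. C. G. Rogers, Coupling of multidimensional diffusions by reflection, \emph{Ann. Probab.} 14 (1986), 860--872.
\bibitem{Mc} R. J. McCann, A convexity principle for interacting gases, \emph{Adv. Math.} 128 (1997), 153--179.
\bibitem{Mo} C. Mooney, A proof of the Krylov--Safonov theorem without localization, \emph{Comm. Partial Differential Equations} 44 (2019), 681--690.
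\bibitem{OV} F. Otto, C. Villani, Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality, \emph{J. Funct. Anal.} 173 (2000), 361--400.
\bibitem{PW} E. Priola, F.-Y. Wang, Gradient estimates for diffusion semigroups with singular coefficients, \emph{J. Funct. Anal.} 236 (2006), 244--264.
\bibitem{RW} M. R\"ockner, F.-Y. Wang, Log-Harnack inequality for stochastic differential equations in Hilbert spaces and its consequences, \emph{Infin. Dimens. Anal. Quantum Probab. Relat. Top.} 13 (2010), 27--37.
\bibitem{Sa} M. V. Safonov, Unimprovability of estimates of H\"older constants for solutions of linear elliptic equations with measurable coefficients, \emph{Mat. Sb.} 132 (1987), 275--288.
\bibitem{SWY} J. Shao, F.-Y. Wang, C. Yuan, Harnack inequalities for stochastic (functional) differential equations with non-Lipschitzian coefficients, \emph{Electron. J. Probab.} 17 (2012), no.~100.
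\bibitem{Ta} M. Talagrand, Transportation cost for Gaussian and other product measures, \emph{Geom. Funct. Anal.} 6 (1996), 587--600.
\bibitem{Vi} C. Villani, \emph{Optimal Transport: Old and New}, Springer, 2009.
\bibitem{W97} F.-Y. Wang, Logarithmic Sobolev inequalities on noncompact Riemannian manifolds, \emph{Probab. Theory Related Fields} 109 (1997), 417--424.
\bibitem{W11} F.-Y. Wang, Harnack inequality for SDE with multiplicative noise and extension to Neumann semigroup on nonconvex manifolds, \emph{Ann. Probab.} 39 (2011), 1449--1467.
\bibitem{WZ} F.-Y. Wang, T. Zhang, Log-Harnack inequality for mild solutions of SPDEs with strongly multiplicative noise, arXiv:1210.6416.
\bibitem{Wi} K.-O. Widman, H\"older continuity of solutions of elliptic systems, \emph{Manuscripta Math.} 5 (1971), 299--308.
\bibitem{Zh} S.-Q. Zhang, Harnack inequality for semilinear SPDE with multiplicative noise, arXiv:1208.2343.
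\end{thebibliography}

\end{document}
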